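\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[]{Scattering poles and the rigidity of arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the inverse scattering problem for the modular surface in the class of negatively curved surfaces with hyperbolic cusps. The scattering poles of such a surface are those of the modular surface, given by the zeros of the Riemann zeta function, if and only if it is a finite cover of the modular surface with one cusp. The scattering determinant singles out the modular surface itself. More generally, if one diagonal entry of the scattering matrix agrees with that of an arithmetic surface, then the curvature is constant and the surface is arithmetic. No eigenvalues are used, and there is no assumption on the topology or on the pinching of the curvature. The main tool is an asymptotic formula for the sojourn times of geodesics that wind many times around a cusp.
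\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Do the zeros of the Riemann zeta function determine the modular surface? A wave sent in from the cusp of $\PSL_2(\bbZ)\backslash\bbH$ comes back multiplied by
\begin{equation}\label{eqn:modular}
\varphi_{\mathrm{mod}}(s)=\frac{\Lambda(2s-1)}{\Lambda(2s)},\qquad \Lambda(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s).
\end{equation}
The poles of this function are $s=1$ and the points $s$ for which $2s$ is a nontrivial zero of $\zeta$. If the metric is changed on a compact set, the reflection coefficient is still defined and meromorphic \cite{cdv}, and its poles can be followed numerically \cite{ls}. The question is whether the metric can be changed without moving them.

This is a case of the inverse scattering problem for surfaces with cusps, whose difficulty is that there is very little data. A surface with $n$ cusps has an $n\times n$ scattering matrix $(\varphi_{ij}(s))$, which records only the part of a wave that is invariant under the rotations of the cusps. Cusp forms are invisible to it, and on the modular surface they account for the whole leading term of the Weyl law. The heat invariants, which are the usual means of detecting constant curvature, are therefore not available.

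We work with complete oriented surfaces, possibly with orbifold points, which consist of finitely many hyperbolic cusps outside a compact set; see Definition \ref{defn:surface}. The \emph{scattering poles} are the poles of $\varphi=\det(\varphi_{ij})$, counted with multiplicity.

\begin{thm}\label{thm:modular}
Let $X$ be a negatively curved surface with cusps. Then $X$ has the same scattering poles as the modular surface if and only if it is isometric to $\Gamma\backslash\bbH$, where $\Gamma\subset\PSL_2(\bbZ)$ is a subgroup of finite index with one cusp. If $m$ is the index, then $\varphi(s)=m^{1-2s}\varphi_{\mathrm{mod}}(s)$. In particular, $\varphi=\varphi_{\mathrm{mod}}$ only for the modular surface.
\end{thm}

Subgroups with one cusp are called cycloidal, and it is classical that they have these poles \cite{v}. The content of the theorem is that there are no other examples.

A hyperbolic surface with cusps is \emph{arithmetic} if it is isometric to $\Gamma\backslash\bbH$ with $\Gamma$ commensurable with $\PSL_2(\bbZ)$. This includes all congruence surfaces. For these surfaces it is enough to observe a single cusp.

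\begin{thm}\label{thm:arithmetic}
Let $X$ be a negatively curved surface with cusps. If a diagonal entry of its scattering matrix equals a diagonal entry of the scattering matrix of an arithmetic surface, then $X$ has constant curvature $-1$ and is arithmetic. This entry determines $X$ up to finitely many isometry classes.
\end{thm}

Theorem \ref{mainthm} is a slightly more general statement. Negative curvature is essential to our proofs, and we do not know whether it can be dropped.

The closest earlier results use more data. M\"uller \cite{mu} proved that the scattering poles together with the eigenvalues determine a hyperbolic surface of finite area, among hyperbolic surfaces, up to finitely many possibilities. Isozaki, Kurylev and Lassas \cite{ikl} recover an arbitrary metric from a generalized scattering matrix, of infinite size, which includes the response to exponentially growing waves in every Fourier mode of a cusp. In the other direction, Sunada's construction produces nonisometric surfaces with the same scattering data \cite{be,z1}. We know of no earlier result in which the ordinary scattering matrix forces constant curvature. The corresponding question for closed manifolds, whether the spectrum distinguishes a hyperbolic metric from other negatively curved ones, is due to Besson, Courtois and Gallot \cite[Problem 4.3]{z2}. See \cite{hu,ddmo} for recent work on its analogue for the length spectrum.

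Our starting point is Guillemin's observation \cite{g} that the scattering matrix detects the \emph{sojourn times} of the geodesics that come from a cusp and return to a cusp. In variable curvature this was developed by Zelditch \cite{z1} and Bonthonneau \cite{bo}. Each such geodesic appears with the weight $J^{-1/2}$, where $J$ measures the divergence of nearby geodesics. On an arithmetic surface the sojourn times have exponentially large multiplicities, and the data give only the total weight at each time. They do not say whether this weight comes from many very unstable geodesics or from fewer, less unstable ones.

We get around this by letting geodesics wind around the cusp. Two scattered geodesics, with sojourn times $T,T'$ and positions $x,x'$ in the cusp, can be joined by $k$ turns around the cusp. The result has a sojourn time $T_k$ satisfying
$$
e^{T_k/2}=e^{(T+T')/2}(k+x'-x)+O(1/k).
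$$
If the left side is always an integer, then $x'-x$ is a fraction with a controlled denominator. Since a scattered geodesic is determined by its position, counting fractions bounds the number of geodesics. Once this bound is known, two classical entropy inequalities, due to Katok \cite{k} and to Manning and Freire--Ma\~n\'e \cite{ma,fm}, are forced to be equalities. In constant curvature the formula above is exact, and arithmetic progressions produced in this way by a parabolic element were used by Schmutz \cite{s} and by Geninska and Leuzinger \cite{gl} to characterize arithmetic Fuchsian groups.

In \S\ref{sec:geodesics} we describe the scattered geodesics, and in \S\ref{sec:kernel} we explain how they appear in the scattering matrix. This material is known, but we include proofs in the form that we need. Section \ref{sec:counting} contains the asymptotic formula and the resulting count. We prove Theorem \ref{thm:arithmetic} in \S\ref{sec:inverse} and Theorem \ref{thm:modular} in \S\ref{sec:modular}.

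\section{Scattered geodesics}\label{sec:geodesics}

\begin{defn}\label{defn:surface}
A \emph{surface with cusps} is a connected, oriented, complete, smooth Riemannian $2$-orbifold $X$ which is the union of a compact set and $n\geq1$ disjoint cusps $Z_1,\dots,Z_n$. Each cusp is isometric to
$$
(\bbR/\bbZ)_x\times[Y,\infty)_y\quad\text{with the metric}\quad y^{-2}(dx^2+dy^2).
$$
\end{defn}

Since $x$ has period $1$, the function $y$ is determined by the metric. We take $Y$ so large that each cusp extends isometrically down to height $Y/2$, the extensions still being disjoint.

From now on the curvature $K$ is negative. Then $K$ is Lipschitz, and
$$
-\kappa_2^2\leq K\leq-\kappa_1^2\quad\text{for some}\quad 0<\kappa_1\leq1\leq\kappa_2 .
$$
We have $X=\Gamma\backslash\widetilde X$, where $\widetilde X$ is a smooth simply connected surface and $\Gamma$ is a finitely generated discrete group of isometries with a torsion-free subgroup of finite index.

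By a \emph{horoball} we will always mean a component $H\subset\widetilde X$ of the preimage of some $Z_i$. It is convex and isometric to $\{y\geq Y\}\subset\bbH$, and its stabilizer is generated by $x\mapsto x+1$. Distinct horoballs are at distance at least $1$ from each other. The vertical lines of $H$ extend to geodesics which foliate $\widetilde X$. This gives global coordinates $(x,r_H)$ in which the metric is
$$
dr_H^2+j_H^2\,dx^2 .
$$
On $H$ we have $r_H=-\log y$ and $j_H=1/y$, and outside $H$ we have $r_H=\dist(\cdot,H)-\log Y$. Along each leaf, $j_H$ is a positive solution of the Jacobi equation $j''+Kj=0$. Hence $U_H=j_H'/j_H$ solves the Riccati equation
\begin{equation}\label{eqn:riccati}
U'+U^2+K=0 .
\end{equation}
It equals $1$ on $H$, and so it stays in $[\kappa_1,\kappa_2]$.

Two distinct horoballs $H,H'$ have exactly one common perpendicular. Its extension is the only geodesic that is vertical in both, and we call it the \emph{scattered geodesic} from $H$ to $H'$. Along it the quantities
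\begin{equation}\label{eqn:TJ}
T(H,H')=r_H+r_{H'},\qquad J(H,H')=\tfrac12\,j_Hj_{H'}(U_H+U_{H'})
\end{equation}
are constant, the second because it is half of a Wronskian. The first is the \emph{sojourn time}, and it equals $\dist(H,H')-2\log Y$. Modulo $\Gamma$, only finitely many pairs have sojourn time below a given bound.

\begin{lemma}\label{lemma:critical}
Let $H\neq H'$, let $(x,y)$ be the coordinates of $H'$, and fix $y\geq Y$. The function $f(x)=r_H(x,y)$ is proper and has just one critical point, which lies on the scattered geodesic. At this point
$$
f=T(H,H')+\log y,\qquad f''=\frac{2J(H,H')}{y\,j_H}>0 .
$$
\end{lemma}

\begin{proof}
The sets $\{r_H\leq t\}\cap H'$ are compact, because $r_H$ and $r_{H'}$ are Busemann functions with different centers and $K\leq-\kappa_1^2$. So $f$ is proper. At a critical point the gradient line of $r_H$ is vertical in $H'$, and hence is the scattered geodesic. There the Hessian of $r_H$ in the unit horizontal direction is $U_H$, and the curvature vector of the horocycle is $\nabla r_H$. Since $x/y$ is arclength on the horocycle, $f''=(U_H+1)/y^2$. Now use \eqref{eqn:TJ} with $j_{H'}=1/y$ and $U_{H'}=1$.
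\end{proof}

We will mostly be concerned with the first cusp. Fix a horoball $H_0$ over $Z_1$, and let $p\in\Gamma$ act on it by $x\mapsto x+1$. Let $\cH$ be the set of all other horoballs over $Z_1$. For $H\in\cH$ put
$$
T_H=T(H_0,H),\qquad J_H=J(H_0,H),
$$
and let $x_H$ be the $x$-coordinate in $H_0$ of the scattered geodesic joining $H_0$ to $H$. The map $H\mapsto x_H$ is injective, and $x_{pH}=x_H+1$. Thus the scattered geodesics of $X$ from $Z_1$ to itself are indexed by
$$
\cH^{\circ}=\{H\in\cH:\ 0\leq x_H<1\}.
$$

Suppose that $K=-1$, so that $\widetilde X=\bbH$ and $H_0=\{y\geq Y\}$. If $H=\gamma H_0$ with $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, then
\begin{equation}\label{eqn:hyperbolic}
x_H=a/c,\qquad e^{T_H/2}=|c|,\qquad J_H=e^{T_H}.
\end{equation}

\section{Singularities of the scattering kernel}\label{sec:kernel}

We recall the basic facts about scattering on $X$; see \cite{lp,cdv,mu}. Let $\Delta\geq0$ be the Laplacian. For $\operatorname{Re}s>1$ there is a unique solution $E_i$ of $\Delta E_i=s(1-s)E_i$ which differs by an $L^2$ function from the function equal to $y^s$ on $Z_i$ and to $0$ elsewhere. The scattering matrix is defined by
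$$
\int_0^1E_i\,dx=\delta_{ij}y^s+\varphi_{ij}(s)y^{1-s}\quad\text{on }Z_j .
$$
It extends meromorphically to $\bbC$ and has finitely many poles in $\operatorname{Re}s\geq\frac12$. Its determinant satisfies $\varphi(s)\varphi(1-s)=1$ and has modulus $1$ on the line $\operatorname{Re}s=\frac12$.

There is an equivalent description in terms of waves. Let $u_i$ be the solution of $(\partial_t^2+\Delta-\frac14)u_i=0$ which, for $t\ll0$, is supported in $Z_i$ and equals $y^{1/2}\delta(t+\log y)$. In a cusp, $y^{-1/2}\int_0^1u_i\,dx$ solves the one-dimensional wave equation in $(t,\log y)$. Therefore
\begin{equation}\label{eqn:zeromode}
\int_0^1u_i\,dx=y^{1/2}\bigl(\delta_{ij}\,\delta(t+\log y)+\sigma_{ij}(t-\log y)\bigr)\quad\text{on }Z_j
\end{equation}
for a distribution $\sigma_{ij}$ supported in $[-2\log Y,\infty)$. For $\operatorname{Re}s>1$ we have $E_i=\int u_i\,e^{-(s-1/2)t}dt$, and so
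\begin{equation}\label{eqn:laplace}
\varphi_{ij}(s)=\int\sigma_{ij}(t)\,e^{-(s-1/2)t}\,dt .
\end{equation}
In particular $\varphi_{ij}$ determines the \emph{scattering kernel} $\sigma_{ij}$. The next statement is the leading term of the expansions in \cite{g,z1,bo}.

\begin{prop}\label{prop:kernel}
The distribution
$$
\sigma_{ij}(t)-\sum_{(H,H')}J(H,H')^{-1/2}\,\bigl(t-T(H,H')\bigr)_+^{-1/2}
$$
is a locally bounded function. The sum is over the $\Gamma$-classes of pairs of distinct horoballs with $H$ over $Z_i$ and $H'$ over $Z_j$.
\end{prop}

\begin{proof}
For a horoball $H$, let $u_H$ be the solution of the wave equation on $\widetilde X$ which equals $e^{-r_H/2}\delta(t-r_H)$ for $t<-\log Y$. The phase $r_H$ is smooth on all of $\widetilde X$, so the progressing wave construction applies globally. The first transport equation is $2A'+U_HA=0$, with solution $A=j_H^{-1/2}$. Solving the further transport equations gives terms $A_l\,(t-r_H)_+^l$, $l\geq0$, with $A_l$ smooth and zero on $H$. After finitely many steps the error has as many derivatives as we wish, and it is supported in $\{t\geq r_H\geq-\log Y\}$. We remove it by solving a forward Cauchy problem. Thus
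\begin{equation}\label{eqn:progressing}
u_H=j_H^{-1/2}\,\delta(t-r_H)+w_H,
\end{equation}
where $w_H$ is locally bounded and, by finite propagation speed, supported in $\{t\geq r_H\}$.

The sum of the $u_H$ over all horoballs over $Z_i$ is locally finite, and it is the lift of $u_i$. Fix $H'$ over $Z_j$ and a height $y>Y$. The term $H=H'$, which occurs only if $i=j$, gives the incoming wave in \eqref{eqn:zeromode}. Unfolding the other terms, we get
$$
y^{1/2}\sigma_{ij}(t-\log y)=\sum_H\int_\bbR u_H(t,x,y)\,dx,
$$
where $H\neq H'$ runs over the horoballs over $Z_i$ modulo the stabilizer of $H'$. Only finitely many terms are nonzero when $t$ is bounded.

We apply Lemma \ref{lemma:critical} to each term. Since $f$ is proper, $w_H$ contributes a locally bounded function of $t$. Since $f$ has a single critical point, which is a nondegenerate minimum, the first term of \eqref{eqn:progressing} contributes a locally bounded function plus
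$$
j_H^{-1/2}\sqrt{2/f''}\,\bigl(t-\min f\bigr)_+^{-1/2}=y^{1/2}J(H,H')^{-1/2}\bigl(t-\log y-T(H,H')\bigr)_+^{-1/2}.
$$
This proves the proposition.
\end{proof}

All the coefficients in this formula are positive, so there is no cancellation. Hence $\varphi_{11}$ determines the set $\{T_H:H\in\cH\}$, together with the measure
\begin{equation}\label{eqn:measure}
\nu_X=\sum_{H\in\cH^\circ}J_H^{-1/2}\,\delta_{T_H}.
\end{equation}

We will need one fact about this measure in constant curvature. For a positive integer $L$ let
$$
\cH_L=\{H\in\cH^\circ:\ L\leq\dist(H_0,H)<L+1\}.
$$

\begin{lemma}\label{lemma:pole}
If $K=-1$, then
$$
\limsup_{L\to\infty}e^{-L}\,\#\cH_L>0\qquad\text{and}\qquad\limsup_{T\to\infty}e^{-T/2}\,\nu_X\bigl((-\infty,T]\bigr)>0 .
$$
\end{lemma}

\begin{proof}
For $\operatorname{Re}s>1$ we have the classical formula
$$
\varphi_{11}(s)=\sqrt\pi\,\frac{\Gamma(s-\frac12)}{\Gamma(s)}\sum_{H\in\cH^\circ}e^{-sT_H},
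$$
and $\varphi_{11}$ has a simple pole at $s=1$ with residue $1/\operatorname{area}(X)$ \cite[Chaps.~3 and 6]{i}. If $\#\cH_L$ were $o(e^L)$, then $(s-1)\varphi_{11}(s)$ would tend to $0$ as $s\downarrow1$. This proves the first assertion, and the second follows because $J_H=e^{T_H}$.
\end{proof}

\section{Counting scattered geodesics}\label{sec:counting}

We return to variable curvature. The positions $x_H$ do not appear in Proposition \ref{prop:kernel}. They do, however, affect the sojourn times of geodesics with large winding number.

\begin{prop}\label{prop:winding}
Let $H,H'\in\cH$. As $k\to+\infty$,
$$
e^{T(H,\,p^kH')/2}=e^{(T_H+T_{H'})/2}\,(k+x_{H'}-x_H)+O(1/k).
$$
\end{prop}

\begin{proof}
For $\xi,\xi'\in[-1,1]$ consider the points
$$
z=(x_H+\xi,\,Y),\qquad z'=(k+x_{H'}+\xi',\,Y)
$$
of $\partial H_0$, and put
$$
F_k(\xi,\xi')=r_H(z)+\dist(z,z')+r_{p^kH'}(z').
$$
The first and last terms do not depend on $k$. By Lemma \ref{lemma:critical} their sum equals $T_H+T_{H'}+2\log Y$ at the origin, and it exceeds this value by at least $\epsilon(\xi^2+\xi'^2)$ on the square, for some $\epsilon>0$. Since $H_0$ is convex, the middle term is a hyperbolic distance. With $D=k+x_{H'}-x_H$ it is
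$$
2\operatorname{arsinh}\frac{D+\xi'-\xi}{2Y}=2\log\frac DY+O\Bigl(\frac{|\xi|+|\xi'|}{k}\Bigr)+O(k^{-2}).
$$
It follows that the minimum of $F_k$ is attained at a point with $\xi,\xi'=O(1/k)$, and that
\begin{equation}\label{eqn:min}
\min F_k=T_H+T_{H'}+2\log D+O(k^{-2}).
\end{equation}

For large $k$ this point is interior, so it is a critical point. Consider the path which follows the gradient line of $r_H$ up to $z$, then the segment from $z$ to $z'$, and then the descending gradient line of $r_{p^kH'}$. The equation $\partial_\xi F_k=0$ says that its two unit tangent vectors at $z$ have the same component along $\partial H_0$. Both point into $H_0$: the first because $\xi$ is small, and the second because the segment lies in $H_0$. So they are equal. The same argument applies at $z'$. The path is therefore a geodesic, and it is vertical in $H$ and in $p^kH'$. By \eqref{eqn:TJ}, its sojourn time is $\min F_k$. Exponentiating \eqref{eqn:min} gives the result.
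\end{proof}

\begin{thm}\label{thm:count}
Suppose that there are $\omega_1,\dots,\omega_N>0$ such that
\begin{equation}\label{eqn:lattices}
e^{T_H/2}\in\omega_1\bbZ\cup\dots\cup\omega_N\bbZ\quad\text{for all }H\in\cH .
\end{equation}
Fix $H_*\in\cH$. There is a constant $C$ such that, for every $H\in\cH$, the number $x_H-x_{H_*}$ is rational with denominator at most $Ce^{T_H/2}$. Consequently
\begin{equation}\label{eqn:count}
\#\{H\in\cH^\circ:\ T_H\leq T\}=O(e^T).
\end{equation}
\end{thm}

\begin{proof}
Fix $H$ and put
$$
\alpha=e^{(T_{H_*}+T_H)/2},\qquad\beta=\alpha\,(x_H-x_{H_*}),\qquad c_k=e^{T(H_*,\,p^kH)/2}.
$$
For large $k$ the pair $(H_*,p^kH)$ is $\Gamma$-equivalent to a pair $(H_0,H')$ with $H'\in\cH$, so $c_k$ lies in one of the groups $\omega_i\bbZ$. Among any $N+1$ consecutive terms, two lie in the same group. Hence there are an index $i$ and an integer $1\leq l\leq N$ such that $c_k,c_{k+l}\in\omega_i\bbZ$ for infinitely many $k$.

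By Proposition \ref{prop:winding}, $c_k=\alpha k+\beta+o(1)$. The set $\omega_i\bbZ$ is closed, so taking limits along these values of $k$ we find first
$$
l\alpha=\lim\,(c_{k+l}-c_k)\in\omega_i\bbZ,\qquad\text{and then}\qquad l\beta=\lim\,(lc_k-kl\alpha)\in\omega_i\bbZ .
$$
Thus $x_H-x_{H_*}$ is the quotient of the integers $l\beta/\omega_i$ and $l\alpha/\omega_i$. This proves the first assertion, with $C=Ne^{T_{H_*}/2}/\min_i\omega_i$. Note that no uniformity in $H$ was needed in Proposition \ref{prop:winding}.

A half-open interval of length $1$ contains at most $Q^2$ fractions with denominator at most $Q$. Since $H\mapsto x_H$ is injective, \eqref{eqn:count} follows.
\end{proof}

\section{Inverse scattering results}\label{sec:inverse}

We now combine the count \eqref{eqn:count} with the weighted count given by $\nu_X$.

\begin{thm}\label{mainthm}
Let $X$ be a negatively curved surface with cusps, and let $X'$ be an arithmetic surface with scattering matrix $(\varphi'_{ij})$. Suppose that
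$$
\varphi_{11}(s)=\omega^{1-2s}\varphi'_{11}(s)\quad\text{for some }\omega>0 .
$$
Then $X$ has constant curvature $-1$ and is arithmetic.
\end{thm}

The proof rests on two inequalities, which we establish first.

\subsection{Tubes around scattered geodesics}

Let $\mu$ be the Liouville probability measure on the unit tangent bundle $SX$, and write $c_w$ for the geodesic with initial velocity $w$. Hopf \cite{ho} proved that the geodesic flow is ergodic on a complete surface of finite area whose curvature lies between two negative constants and has bounded gradient. Applying this to a finite cover without orbifold points, we see that $\mu$ is ergodic.

Along every geodesic, \eqref{eqn:riccati} has a unique solution which is defined for all time and takes values in $[\kappa_1,\kappa_2]$. This defines a continuous function $U$ on $SX$, and on $S\widetilde X$. We have $U(\nabla r_H)=U_H$.

For $H\in\cH_L$, let $z_H\in\partial H_0$ and $z_H'\in\partial H$ be the ends of the common perpendicular. Define the tube
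$$
W_H=\{w\in S\widetilde X:\ \dist(c_w(0),z_H)<1,\ \dist(c_w(L),z'_H)<3\}.
$$

\begin{lemma}\label{lemma:tubes}
There is a constant $C$ such that the following hold for all $L\geq10$.
\begin{enumerate}
\item For $H\in\cH_L$ and $w\in W_H$,
$$
\Bigl|\int_0^LU(\dot c_w(t))\,dt-\log J_H\Bigr|\leq C .
$$
\item Let $\cB\subset SX$ be measurable, and let $\cH_L(\cB)$ be the set of $H\in\cH_L$ for which $W_H$ projects into $\cB$. Then
$$
\sum_{H\in\cH_L(\cB)}J_H^{-1}\leq C\mu(\cB).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be the scattered geodesic from $H_0$ to $H$, with $c(0)=z_H$. Evaluating \eqref{eqn:TJ} at $z'_H$ gives
$$
\log J_H=\log j_{H_0}(z'_H)+O(1)=\int_0^LU(\dot c(t))\,dt+O(1).
$$
The geodesics $c$ and $c_w$ are at bounded distance at the times $0$ and $L$. Since $K\leq-\kappa_1^2$, there is a bounded shift $\tau$ such that
$$
\dist\bigl(c(t),c_w(t+\tau)\bigr)=O\bigl(e^{-\kappa_1t}+e^{-\kappa_1(L-t)}\bigr),\qquad0\leq t\leq L .
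$$
Let $U_1,K_1$ and $U_2,K_2$ be the values of $U,K$ along $c(t)$ and $c_w(t+\tau)$. As $K$ is Lipschitz, $\int_0^L|K_1-K_2|\,dt=O(1)$. By \eqref{eqn:riccati},
$$
(U_1-U_2)'=-(U_1+U_2)(U_1-U_2)-(K_1-K_2).
$$
Since $U_1+U_2\geq2\kappa_1$, we get $\int_0^L|U_1-U_2|\,dt=O(1)$. This proves (1).

For (2), fix $z$ with $\dist(z,z_H)<1$. The circle of radius $L$ about $z$ passes at distance less than $2$ from $z'_H$. So it has an arc of length $1$ inside the ball of radius $3$ about $z'_H$. The derivative of arclength on this circle with respect to the angle at $z$ is the value at time $L$ of the Jacobi field with initial data $(0,1)$. In terms of $h(t)=\exp\int_0^tU(\dot c_w)\geq e^{\kappa_1t}$, this value is
$$
h(L)\int_0^Lh(t)^{-2}\,dt\leq\frac{h(L)}{2\kappa_1}.
$$
By (1) this is $O(J_H)$ on $W_H$. Integrating over $z$, we find that the Liouville volume of $W_H$ is at least a fixed positive multiple of $J_H^{-1}$.

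The points $z'_H$ lie in distinct horoballs, so they are at mutual distance at least $1$. Since the curvature is bounded below, a ball of radius $3$ contains a bounded number of them. Hence the tubes $W_H$, $H\in\cH_L$, have bounded overlap. Finally, they all lie in a fixed compact subset of $S\widetilde X$, because $0\leq x_H<1$. The projection of this subset to $SX$ has bounded multiplicity, and (2) follows.
\end{proof}

\subsection{Two inequalities}

Let $g$ be the metric of $X$, let $A$ be its area, and put
$$
A_0=-\int_XK\,dA .
$$

\begin{lemma}\label{lemma:lower}
Suppose that \eqref{eqn:count} holds and that $\nu_X((-\infty,T])$ is not $o(e^{T/2})$. Then $\int U\,d\mu\geq1$.
\end{lemma}

\begin{proof}
Otherwise choose $\theta$ with $\int U\,d\mu<\theta<1$, and let
$$
\cB_L=\Bigl\{w\in SX:\ \int_0^LU(\dot c_w(t))\,dt>\theta L\Bigr\}.
$$
The ergodic theorem gives $\mu(\cB_L)\to0$.

If $H\in\cH_L\setminus\cH_L(\cB_L)$, then $J_H=O(e^{\theta L})$ by Lemma \ref{lemma:tubes}(1). Applying Lemma \ref{lemma:tubes}(2) with $\cB=SX$, we obtain
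$$
\sum_{H\in\cH_L\setminus\cH_L(\cB_L)}J_H^{-1/2}\leq O(e^{\theta L/2})\sum_{H\in\cH_L}J_H^{-1}=O(e^{\theta L/2}).
$$
For the remaining terms we use the Cauchy--Schwarz inequality, \eqref{eqn:count} and Lemma \ref{lemma:tubes}(2):
$$
\sum_{H\in\cH_L(\cB_L)}J_H^{-1/2}\leq(\#\cH_L)^{1/2}\bigl(C\mu(\cB_L)\bigr)^{1/2}=o(e^{L/2}).
$$
Summing over $L$ gives $\nu_X((-\infty,T])=o(e^{T/2})$, a contradiction.
\end{proof}

The next lemma is Katok's conformal argument \cite{k}, with scattered geodesics in place of closed ones.

\begin{lemma}\label{lemma:upper}
If \eqref{eqn:count} holds, then $A_0\leq A$.
\end{lemma}

\begin{proof}
By the Gauss--Bonnet formula, the orbifold Euler characteristic of $X$ is $-A_0/2\pi<0$. Conformally the cusps are punctured discs. By uniformization, $g=\rho^2g_0$, where $g_0$ is a complete hyperbolic orbifold metric of area $A_0$. Near a puncture each of the two metrics has the form $|d\zeta|^2/(|\zeta|\log|\zeta|)^2$ in some holomorphic coordinate $\zeta$, so $\rho$ tends to $1$ there. In particular $\rho$ is bounded.

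Suppose that $A<A_0$. By the Cauchy--Schwarz inequality we can choose $\theta$ with
$$
\frac1{A_0}\int_X\rho\,dA_0\leq\Bigl(\frac A{A_0}\Bigr)^{1/2}<\theta<1 .
$$
Choose the cusps of $g_0$ inside those of $g$. Inclusion then gives a $\Gamma$-equivariant bijection between the horoballs of the two metrics. Until the last sentence of the proof, all objects refer to $g_0$ unless they carry the subscript $g$. Let
$$
\cB_L=\Bigl\{w\in SX:\ \int_0^L\rho(c_w(t))\,dt>\theta L\Bigr\}.
$$
Again $\mu(\cB_L)\to0$. Since $J_H=e^{T_H}$, Lemma \ref{lemma:tubes}(2) gives $\#\cH_L(\cB_L)=o(e^L)$. By Lemma \ref{lemma:pole}, there is $\epsilon>0$ such that $\cH_L\setminus\cH_L(\cB_L)$ has at least $\epsilon e^L$ elements for infinitely many $L$.

For each such element $H$ there is $w\in W_H$ for which the $g$-length of $c_w([0,L])$ is at most $\theta L$. Therefore
$$
\dist_g(z_H,z'_H)\leq\theta L+4\sup\rho .
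$$
So for infinitely many $L$ the metric $g$ has at least $\epsilon e^L$ scattered geodesics from $Z_1$ to itself with sojourn time at most $\theta L+O(1)$, which contradicts \eqref{eqn:count}.
\end{proof}

\subsection{Arithmetic surfaces}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Write $X'=\Gamma'\backslash\bbH$, with $\Gamma'$ commensurable with $\PSL_2(\bbZ)$. The cusps of $\Gamma'$ are rational, so after a conjugation in $\PSL_2(\bbZ)$ the first one is at $\infty$. Let $\lambda$ be its width. The group $\Gamma'$ lies in the commensurator $\PGL_2^+(\bbQ)$. It is thus a finite union of cosets of $\Gamma'\cap\PSL_2(\bbZ)$, with representatives $M_i/\sqrt{\det M_i}$, where the $M_i$ are integer matrices. Rescaling the width to $1$ multiplies all lower left entries by $\lambda$. By \eqref{eqn:hyperbolic}, the numbers $e^{T/2}$ attached to the first cusp of $X'$ lie in the union of the groups $\lambda(\det M_i)^{-1/2}\bbZ$.

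By \eqref{eqn:laplace} and Proposition \ref{prop:kernel}, the measure $\nu_X$ is the translate of $\nu_{X'}$ by $2\log\omega$. Hence $X$ satisfies \eqref{eqn:lattices}, and Theorem \ref{thm:count} gives \eqref{eqn:count}. Moreover $\nu_X((-\infty,T])$ is not $o(e^{T/2})$, by Lemma \ref{lemma:pole} applied to $X'$. So Lemmas \ref{lemma:lower} and \ref{lemma:upper} both apply.

The function $U$ and its derivative along the flow are bounded, and $\mu$ is invariant. Integrating \eqref{eqn:riccati} as in \cite{ma,fm}, we get $\int U^2d\mu=A_0/A$. Therefore
$$
\int(U-1)^2\,d\mu=\frac{A_0}A-2\int U\,d\mu+1\leq0 .
$$
Thus $U=1$, and \eqref{eqn:riccati} gives $K=-1$.

It remains to prove arithmeticity. We may now regard $\Gamma$ as a lattice in $\PSL_2(\bbR)$, with $H_0=\{y\geq Y\}$. Conjugate by a translation so that $x_{H_*}=0$. By Theorem \ref{thm:count} and \eqref{eqn:hyperbolic}, the infinite set $\Gamma\cdot\infty$ lies in $\bbQ\cup\{\infty\}$. A M\"obius transformation taking three rational points to rational points is rational, so $\Gamma\subset\PGL_2^+(\bbQ)$.

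The subgroup $\Gamma_2$ generated by the squares in $\Gamma$ lies in $\PSL_2(\bbQ)$, and it has finite index because $\Gamma$ is finitely generated. Write $c(M)$ for the lower left entry of a matrix $M$. By \eqref{eqn:lattices} and \eqref{eqn:hyperbolic}, the numbers $c(\gamma)$, $\gamma\in\Gamma_2$, lie in the union of the cyclic groups $\bbQ\cap\omega_i\bbZ$. So they have a common denominator. Choose $\gamma_1\in\Gamma_2$ with $c(\gamma_1)\neq0$. The four linear forms
$$
c(M),\quad c(\gamma_1M),\quad c(M\gamma_1),\quad c(\gamma_1M\gamma_1)
$$
are a basis of the dual of the space of rational $2\times2$ matrices. Hence all entries of all elements of $\Gamma_2$ have a common denominator. It follows that $\Gamma_2\cdot\bbZ^2$ generates a lattice in $\bbQ^2$, which is invariant under $\Gamma_2$. So $\Gamma_2$ is conjugate to a subgroup of $\PSL_2(\bbZ)$, whose index is finite because the covolume is finite.
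\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arithmetic}]
The first assertion is the case $\omega=1$ of Theorem \ref{mainthm}. The residue of $\varphi_{11}$ at $s=1$ determines the area of $X$. By a theorem of Borel \cite{bor}, there are only finitely many conjugacy classes of arithmetic Fuchsian groups of bounded covolume.
\end{proof}

\section{The modular surface}\label{sec:modular}

To deduce Theorem \ref{thm:modular} we must pass from the poles of the determinant to an entry of the scattering matrix. The first half of the next proof is the usual factorization of the determinant; compare \cite{mu}.

\begin{lemma}\label{lemma:poles}
If a negatively curved surface with cusps has the same scattering poles as the modular surface, then it has one cusp, and $\varphi(s)=\omega^{1-2s}\varphi_{\mathrm{mod}}(s)$ for some $\omega>0$.
\end{lemma}

\begin{proof}
By the functional equation, $\varphi$ and $\varphi_{\mathrm{mod}}$ also have the same zeros. So $R=\varphi/\varphi_{\mathrm{mod}}$ is entire, has no zeros, and has modulus $1$ on the line $\operatorname{Re}s=\frac12$.

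The functions $Y^{1-2s}\varphi_{ij}(s)$ are polynomially bounded in $\operatorname{Re}s\geq\frac12$ outside a compact set. For $\operatorname{Re}s\geq2$ this follows from \eqref{eqn:laplace}, and in the remaining strip it follows from the Maass--Selberg relation \cite{lp,mu}. The same applies to the modular surface. Hence $R$ is a quotient of two bounded holomorphic functions in the half-plane $\operatorname{Re}s>\frac12$. In its Nevanlinna factorization the Blaschke and outer factors are trivial. The singular measure is concentrated at infinity, because $R$ is holomorphic and nonzero across the boundary line. Therefore
$$
R(s)=\eta\,\omega^{1-2s},\qquad|\eta|=1,\quad\omega>0 .
$$

It follows that $\varphi$ is the transform \eqref{eqn:laplace} of $\eta$ times a translate of the scattering kernel of the modular surface. By Proposition \ref{prop:kernel}, this function is not locally bounded. On the other hand, $\varphi$ is the transform of the determinant of $(\sigma_{ij})$, taken with respect to convolution. The $\sigma_{ij}$ are supported in a half-line and are locally bounded apart from terms $(t-T)_+^{-1/2}$. The convolution of two such terms is bounded. So for $n\geq2$ the determinant would be locally bounded, and we conclude that $n=1$. Finally $\eta=1$, since the coefficients in Proposition \ref{prop:kernel} are positive.
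\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modular}]
Let $\Gamma\subset\PSL_2(\bbZ)$ have index $m$ and one cusp. The cusp has width $m$, so its normalized height is $y/m$. By uniqueness, the function $E_1$ of $\Gamma\backslash\bbH$ is $m^{-s}$ times the lift of that of the modular surface. Its constant term is
$$
(y/m)^s+m^{1-2s}\varphi_{\mathrm{mod}}(s)\,(y/m)^{1-s}.
$$
This gives the formula for $\varphi$ and shows that the poles are those of $\varphi_{\mathrm{mod}}$.

Conversely, suppose that $X$ has these poles. By Lemma \ref{lemma:poles} and Theorem \ref{mainthm}, $X=\Gamma\backslash\bbH$ for a lattice $\Gamma$ with one cusp, which we place at $\infty$ with width $1$. For the modular surface the numbers $e^{T/2}$ are exactly the positive integers. So by Proposition \ref{prop:kernel} and \eqref{eqn:hyperbolic}, the nonzero values of $|c(\gamma)|$, $\gamma\in\Gamma$, are exactly the positive integer multiples of $\omega$.

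Conjugate $\Gamma$ by $z\mapsto\omega z$. Now every $c(\gamma)$ is an integer, and some $\gamma_0\in\Gamma$ has $c(\gamma_0)=1$. A further conjugation by a translation leaves the lower left entries unchanged, and brings $\gamma_0$ to the form
$$
\gamma_0=\begin{pmatrix}a_0&-1\\1&0\end{pmatrix}.
$$
Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$. Then $a=c(\gamma_0\gamma)$ is an integer. Thus all upper left entries in $\Gamma$ are integers, including $a_0$. The first column of $\gamma\gamma_0$ is therefore integral. Its entries are $aa_0+b$ and $ca_0+d$, so $b$ and $d$ are integers as well. Hence $\Gamma\subset\PSL_2(\bbZ)$, and the index is finite because $X$ has finite area.
\end{proof}

A subgroup of index $m$ without torsion and with one cusp has Euler characteristic $-m/6$. In genus $\mathsf g$ this means that $m=12\mathsf g-6$, so only finitely many smooth surfaces of each genus occur in Theorem \ref{thm:modular}. In genus one the poles give uniqueness.

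\begin{cor}
Let $X$ be a once-punctured torus, without orbifold points, with a negatively curved metric and a hyperbolic cusp. If its scattering poles are those of \eqref{eqn:modular}, then $X$ is isometric to the quotient of $\bbH$ by the commutator subgroup of $\PSL_2(\bbZ)$.
\end{cor}

\begin{proof}
Conjugacy classes of torsion-free subgroups of index $6$ correspond to connected trivalent ribbon graphs with two vertices, and cusps correspond to faces. Of the three such graphs, only the nonplanar theta graph has one face. So there is just one class with one cusp. The commutator subgroup is torsion-free, has index $6$ and has one cusp, and therefore represents this class.
\end{proof}

\begin{thebibliography}{99}

\bibitem{be} P.~B\'erard, \emph{Transplantation et isospectralit\'e I}, Math. Ann. \textbf{292} (1992), 547--559.

\bibitem{bo} Y.~Bonthonneau, \emph{Resonance-free regions for negatively curved manifolds with cusps}, Amer. J. Math. \textbf{140} (2018), 821--877.

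\bibitem{bor} A.~Borel, \emph{Commensurability classes and volumes of hyperbolic $3$-manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{8} (1981), 1--33.

\bibitem{cdv} Y.~Colin de Verdi\`ere, \emph{Pseudo-laplaciens II}, Ann. Inst. Fourier \textbf{33} (1983), 87--113.

\bibitem{ddmo} J.~DeWitt, S.~Durham, J.~Marshall Reber and T.~A.~O'Hare, \emph{A finite Livshits theorem and local length spectrum rigidity}, arXiv:2609.23762.

\bibitem{fm} A.~Freire and R.~Ma\~n\'e, \emph{On the entropy of the geodesic flow in manifolds without conjugate points}, Invent. Math. \textbf{69} (1982), 375--392.

\bibitem{gl} S.~Geninska and E.~Leuzinger, \emph{A geometric characterization of arithmetic Fuchsian groups}, Duke Math. J. \textbf{142} (2008), 111--125.

\bibitem{g} V.~Guillemin, \emph{Sojourn times and asymptotic properties of the scattering matrix}, Publ. Res. Inst. Math. Sci. \textbf{12} (1976/77), supplement, 69--88.

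\bibitem{ho} E.~Hopf, \emph{Statistik der geod\"atischen Linien in Mannigfaltigkeiten negativer Kr\"ummung}, Ber. Verh. S\"achs. Akad. Wiss. Leipzig \textbf{91} (1939), 261--304.

\bibitem{hu} T.~Humbert, \emph{Local unmarked length spectrum rigidity for hyperbolic surfaces}, arXiv:2609.29188.

\bibitem{ikl} H.~Isozaki, Y.~Kurylev and M.~Lassas, \emph{Conic singularities, generalized scattering matrix, and inverse scattering on asymptotically hyperbolic surfaces}, J. Reine Angew. Math. \textbf{724} (2017), 53--103.

\bibitem{i} H.~Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Graduate Studies in Mathematics 53, Amer. Math. Soc., 2002.

\bibitem{k} A.~Katok, \emph{Entropy and closed geodesics}, Ergodic Theory Dynam. Systems \textbf{2} (1982), 339--365.

\bibitem{lp} P.~D.~Lax and R.~S.~Phillips, \emph{Scattering theory for automorphic functions}, Annals of Mathematics Studies 87, Princeton Univ. Press, 1976.

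\bibitem{ls} M.~Levitin and A.~Strohmaier, \emph{Computations of eigenvalues and resonances on perturbed hyperbolic surfaces with cusps}, Int. Math. Res. Not. (2021), 4003--4050.

\bibitem{ma} A.~Manning, \emph{Curvature bounds for the entropy of the geodesic flow on a surface}, J. London Math. Soc. (2) \textbf{24} (1981), 351--357.

\bibitem{mu} W.~M\"uller, \emph{Spectral geometry and scattering theory for certain complete surfaces of finite volume}, Invent. Math. \textbf{109} (1992), 265--305.

\bibitem{s} P.~Schmutz, \emph{Arithmetic groups and the length spectrum of Riemann surfaces}, Duke Math. J. \textbf{84} (1996), 199--215.

\bibitem{v} A.~B.~Venkov, \emph{Spectral theory of automorphic functions and its applications}, Kluwer, 1990.

\bibitem{z1} S.~Zelditch, \emph{Kuznecov sum formulae and Szeg\H{o} limit formulae on manifolds}, Comm. Partial Differential Equations \textbf{17} (1992), 221--260.

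\bibitem{z2} S.~Zelditch, \emph{Survey of the inverse spectral problem}, arXiv:math/0402356.

\end{thebibliography}

\end{document}
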